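\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The $L^2$ norm of a higher rank Maass form on a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform upper and lower bounds for the $L^2$ norm of a Maass form with regular spectral parameter on a curved hypersurface in higher rank, and quantum unique ergodicity for the restrictions of Hecke--Maass forms.
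\end{abstract}

\maketitle

\section{Introduction}
Restricting an eigenfunction of the Laplacian to a submanifold is a sensitive test of how evenly it is spread out, since the usual equidistribution theorems do not see sets of measure zero. An $L^2$-normalized eigenfunction of frequency $T$ on a compact manifold has $L^2$ norm $O(T^{1/4})$ on a hypersurface, and $O(T^{1/6})$ if the hypersurface is curved \cite{BGT} \cite{Hu}. With chaotic dynamics one expects much more. Unless a symmetry intervenes, the restricted norm should be bounded above and below, and the restrictions should equidistribute along the whole sequence of eigenfunctions. This is the problem of quantum unique ergodic restriction. We solve it for curved hypersurfaces in the higher rank setting where Silberman and Venkatesh \cite{SV2} proved quantum unique ergodicity. The upper and lower bounds hold more generally and need no Hecke operators.

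Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} proved equidistribution on asymmetric hypersurfaces for ergodic geodesic flows, along a subsequence of density one. The general results for full sequences concern Cauchy data, where the normal derivative is added to the restriction \cite{CTZ} \cite{GZ}. On the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} determined the restricted norm up to $T^{\varepsilon}$ on certain special curves. Young \cite{Y} conjectured equidistribution on the imaginary axis, and Sun and Zhang \cite{SZ} have obtained this under the Lindel\"of hypothesis. For flat tori, Bourgain and Rudnick conjectured uniform upper and lower bounds on curved hypersurfaces and proved them in dimensions two and three \cite{BR2}; for the upper bound in all dimensions see \cite{GZZ}. They also raised the question of which hypersurfaces can lie in the zero sets of eigenfunctions with arbitrarily large eigenvalues \cite{BR1}. Additional commuting operators are known to improve $L^p$ bounds \cite{Ma1} \cite{Ta} \cite{HHH}. The restriction results closest to ours in spirit are Toth's logarithmic upper bound on generic curves in integrable surfaces \cite{To} and the lower bounds of Wu and Xiao for integrable systems \cite{WX}. Restrictions to flats in higher rank were studied by Marshall \cite{Ma2}.

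Our setting is as follows. Let $G$ be a connected simple Lie group with finite center and real rank $r\geq 2$, let $S=G/K$ be its symmetric space, and let $\Gamma\subset G$ be a cocompact lattice. A \emph{Maass form} is a $\Gamma$-invariant joint eigenfunction $\phi$ of the invariant differential operators on $S$, normalized so that $|\phi|^2$ has mean value $1$ on $\Gamma\backslash S$. Let $\fa_+$ be the open Weyl chamber and fix a closed cone $\cC\subset\fa_+\cup\{0\}$. \emph{We always assume that the spectral parameter $\nu$ of $\phi$ lies in $\cC$.} Let $Y\subset S$ be a smooth embedded submanifold, not necessarily closed, with Riemannian measure $dy$. Fix a nonzero function $\psi\in C_c(Y)$ with $\psi\geq0$, and put
\begin{equation}
\cN(\phi)=\int_Y\psi(y)|\phi(y)|^2\,dy .
\end{equation}
A submanifold of $\Gamma\backslash S$ is handled by cutting it into pieces and lifting them. We call a hypersurface \emph{curved} if its second fundamental form is definite at every point. Small geodesic spheres are examples.

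\begin{theorem}\label{thm:upper}
If $Y$ is a curved hypersurface, then $\cN(\phi)\ll 1$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $G=SL_n(\R)$ with $n\geq3$. Suppose that $n=3$, or that $\Gamma$ is commensurable with the group of norm one units of an order in a central division algebra over $\mathbb Q$. If $Y$ is any submanifold of codimension between $1$ and $n-2$, then $\cN(\phi)\gg1$ for all sufficiently large $|\nu|$. If $Y$ is any hypersurface, then
\begin{equation}
\liminf_{|\nu|\to\infty}\cN(\phi)\geq c_0\int_Y\psi\,dy .
\end{equation}
Here $c_0=\frac14$ in the first case, and $c_0=(\frac{n+1}2-t)/(n-t)$ in the second, where $t$ is the largest proper divisor of $n$.
\end{theorem}

\begin{theorem}\label{thm:asymptotic}
Let $n\geq3$ be prime, and let $\Gamma\subset PGL_n(\R)\cong SL_n(\R)$ be the image of the unit group of a maximal order in a central division algebra of degree $n$ over $\mathbb Q$. If $Y$ is a curved hypersurface, then for Hecke--Maass forms $\phi$ we have
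\begin{equation}
\cN(\phi)=\int_Y\psi\,dy+o(1)\qquad\text{as }|\nu|\to\infty .
\end{equation}
\end{theorem}

All three theorems are unconditional and have no exceptional set of forms. We know of no earlier bound or asymptotic of this strength in higher rank. The first two give $\cN(\phi)\asymp1$ for large $|\nu|$ on curved hypersurfaces in \emph{every} compact quotient of $SL_3(\R)/SO(3)$, which is the analogue of the Bourgain--Rudnick conjecture. Theorem \ref{thm:lower} also answers their question on zero sets for these spaces.

\begin{corollary}
For $\Gamma$ as in Theorem \ref{thm:lower}, only finitely many linearly independent Maass forms with $\nu\in\cC$ vanish on a given submanifold of codimension less than the rank.
\end{corollary}

In codimension equal to the rank there is an obstruction. Conjugation by $\mathrm{diag}(1,\dots,1,-1)$ fixes a submanifold of $S$ of codimension $n-1$, and if it normalizes $\Gamma$ then all odd forms vanish there. Our methods say nothing in rank one or when $\nu$ approaches a wall, and they give no rate in Theorem \ref{thm:asymptotic}.

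The proofs rest on two geometric features of higher rank. A joint eigenfunction propagates along flats of dimension $r$, and the contribution of a flat $F$ to $\cN(\phi)$ is governed by $\int_F\delta(f)$, where $f$ is a defining function of $Y$. If $F$ is almost tangent to $Y$ and penetrates to depth $\varepsilon$, this is about $\varepsilon^{r/2-1}$, which is bounded exactly when $r\geq2$. We turn this observation into an operator bound in Section \ref{section:oscillatory} and deduce Theorem \ref{thm:upper} in Section \ref{section:upper}. Rank two is an endpoint where an oscillatory Hilbert transform appears, as it does in the work of Chen and Sogge \cite{CS}. We avoid the loss of a logarithm there by almost orthogonality.

The second feature concerns interference. In rank one, a wave crossing $Y$ and its mirror image have the same tangential frequency, so they may cancel on $Y$. This is why Cauchy data are easier to treat than the restriction alone. In higher rank the frequencies of $\phi$ at a point fill a submanifold of codimension $r$, and we show in Section \ref{section:projection} that the mirror image of such a frequency is almost never another one. This lets us transfer the theorems of Anantharaman and Silberman \cite{AS} and of Silberman and Venkatesh \cite{SV2} from the ambient space to $Y$, in Sections \ref{section:lower} and \ref{section:asymptotics} respectively. The transfer works for all $G$ and $\Gamma$; see Proposition \ref{prop:lower} and Theorem \ref{thm:transfer}.

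Implied constants may depend on $\Gamma$, $\cC$, $Y$, $\psi$ and on fixed cutoff functions, but never on $\nu$ or $\phi$.

\section{Maass forms and Poisson integrals}\label{section:Maass}
We collect here the facts that we need from Helgason's book \cite[Chapters II--III]{He}. Let $\mathfrak g=\fk\oplus\fp$ be the Cartan decomposition, $\fa\subset\fp$ a maximal abelian subspace, $G=NAK$ the Iwasawa decomposition, $M$ the centralizer of $\fa$ in $K$, $W$ the Weyl group, and $\rho$ the half sum of the positive roots. Put $o=eK$, $d=\dim S$ and $m=d-r=\dim K/M$. We use the Killing form to identify $\fp=T_oS$ and $\fa$ with their duals. If $\omega\in\fa$ is regular, then $kM\mapsto\Ad(k)\omega$ embeds $K/M$ in $\fp$, and the tangent space of the image at $\omega$ is $\fa^\perp$.

For $x=gK\in S$ and $b=kM\in K/M$, define $\beta(x,b)\in\fa$ by $k^{-1}g\in N\exp(\beta(x,b))K$. Then
\begin{equation}\label{eq:cocycle}
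\beta(gx,gb)=\beta(x,b)+\beta(go,gb).
\end{equation}
The Poisson integral of $u\in L^2(K/M)$ and the Fourier transform of $v\in C_c^\infty(S)$ are
\[
\cP_\lambda u(x)=\int_{K/M}e^{\langle i\lambda+\rho,\beta(x,b)\rangle}u(b)\,db,\qquad
\widehat v_\lambda(b)=\int_Se^{\langle -i\lambda+\rho,\beta(x,b)\rangle}v(x)\,dx .
\]
The inversion and Plancherel formulas read
\begin{equation}\label{eq:Plancherel}
v=\int_{\fa_+}\cP_\lambda\widehat v_\lambda\,\varpi(\lambda)\,d\lambda,\qquad
\|v\|_2^2=\int_{\fa_+}\|\widehat v_\lambda\|_2^2\,\varpi(\lambda)\,d\lambda,
\end{equation}
where $0\leq\varpi(\lambda)\ll(1+|\lambda|)^m$.

Let $p_1=|\cdot|^2,p_2,\dots,p_r$ be real homogeneous generators of the $W$-invariant polynomials on $\fa$, of degrees $d_i$. They separate the points of $\overline{\fa}_+$, and their gradients are independent at regular points. Let $D_i$ be the invariant differential operator with $D_i\cP_\lambda=p_i(\lambda)\cP_\lambda$. It multiplies $\widehat v_\lambda$ by $p_i(\lambda)$. Its principal symbol is the $G$-invariant extension of $p_i$ to $T^*S$, which we also call $p_i$. A form $\phi$ has spectral parameter $\nu$ if $D_i\phi=p_i(\nu)\phi$ for all $i$. We put
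\begin{equation}\label{eq:P}
h=|\nu|^{-1},\qquad P_i=h^{d_i}\big(D_i-p_i(\nu)\big),
\end{equation}
so that the $P_i$ commute and annihilate $\phi$.

\section{Semiclassical measures}\label{section:measures}
In this section we state what is known about Maass forms in the ambient space. We use the standard semiclassical calculus \cite{Z}. Let $\Psi(S)$ denote the compactly microlocalized $h$-pseudodifferential operators with compactly supported kernels, and let $\Op(q)\in\Psi(S)$ be a quantization of $q\in C_c^\infty(T^*S)$. We use the same notation on $Y$.

Any sequence of Maass forms with $h\to0$ has a subsequence along which $h\nu$ tends to some $\omega\in\fa_+$ and
\[
\langle\Op(q)\phi,\phi\rangle\longrightarrow\int q\,d\mu\qquad(q\in C_c^\infty(T^*S)).
\]
We then say that the subsequence \emph{has semiclassical measure} $\mu$. By ellipticity, its wavefront set and the support of $\mu$ lie in
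\[
\Sigma=\{p_i=p_i(\omega)\text{ for all }i\}=G\cdot(o,\omega)\cong G/M .
\]
Each fiber $\Sigma_x$ is a copy of $\cO=\Ad(K)\omega$. The Hamilton vector fields $X_i$ of the $p_i$ generate the right action of $A$ on $G/M$, and this action preserves $\mu$; see \cite[Section 1.3]{AS}. The orbit of $w=g\cdot(o,\omega)$ projects to the flat $F(w)=gA\cdot o$, whose tangent space is therefore spanned by the vectors $\partial_\xi p_i(w)$. Let $\mu_0$ be the invariant measure on $\Sigma$ given by $dx$ times the invariant probability measure on $\Sigma_x$.

\begin{theorem}[Anantharaman--Silberman {\cite[Section 1.5]{AS}}]\label{thm:AS}
For $\Gamma$ and $c_0$ as in Theorem \ref{thm:lower}, every semiclassical measure satisfies $\mu\geq c_0\mu_0$.
\end{theorem}

\begin{theorem}[Silberman--Venkatesh]\label{thm:SV}
For Hecke--Maass forms as in Theorem \ref{thm:asymptotic}, every semiclassical measure equals $\mu_0$.
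\end{theorem}

\begin{proof}
It is proved in \cite{SV2} (steps (2) and (3) of Section 1.1 there) that if $\Phi_j$ are normalized Hecke eigenfunctions on $\Gamma\backslash G$ and $|\Phi_j|^2dg$ converges weakly to an $A$-invariant measure, then the limit is Haar measure. So we need only see that $\mu$, viewed as an $M$-invariant measure on $G$, is such a limit. This comparison is sketched in \cite{SV1}, and we supply an argument.

For a polynomial $\Pi$ on $\fp$ put $\phi_\Pi(g)=\Pi(-ih\nabla_V)\phi(g\exp V\cdot o)|_{V=0}$, where $V\in\fp$. This is a Hecke eigenfunction on $\Gamma\backslash G$. Let $s:S\to G$ be a smooth section. For fixed $k\in K$, the function $x\mapsto\phi_\Pi(s(x)k)$ is obtained from $\phi$ by a semiclassical differential operator with principal symbol $\Pi((s(x)k)^{-1}\cdot\xi)$. Integrating over $k$, we get for $\theta\in C_c^\infty(G)$ that
\[
\int_G\theta|\phi_\Pi|^2dg\longrightarrow\int_{G/M}\int_K\theta(gk)\,|\Pi(\Ad(k)^{-1}\omega)|^2\,dk\,d\mu(gM).
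\]
By the Stone--Weierstrass theorem on $\cO$, the measure $|\Pi(\Ad(k)^{-1}\omega)|^2dk$ can be made to approach the Haar probability measure of $M$. A diagonal argument finishes the proof.
\end{proof}

\section{An oscillatory integral}\label{section:oscillatory}
The goal of this section is the following estimate.

\begin{proposition}\label{prop:Poisson}
Let $Y_0$ be a compact subset of a curved hypersurface $Y$, and let $\cC'\subset\fa_+\cup\{0\}$ be a closed cone. For $\lambda\in\cC'$ with $|\lambda|\geq1$ we have
\[
\|\cP_\lambda u\|_{L^2(Y_0)}\ll|\lambda|^{-m/2}\|u\|_{L^2(K/M)} .
\]
\end{proposition}

Within this section we write $h=|\lambda|^{-1}$, $\omega=h\lambda$ and $\Phi(x,b)=\langle\omega,\beta(x,b)\rangle$. We may assume that $h$ is small. The group $G$ acts transitively on $S\times K/M$ with stabilizer $M$. For $(x,b)=g\cdot(o,eM)$, let $F(x,b)$ be the flat $gA\cdot o$.

\begin{lemma}\label{lemma:phase}
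The gradient $\nabla_x\Phi(x,b)$ is a unit vector tangent to $F(x,b)$. For fixed $b$, the map $x\mapsto\partial_b\Phi(x,b)$ is a submersion which is constant on each flat $F(x,b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle}, $\nabla_x\Phi$ is $G$-equivariant, and $\nabla_x\Phi(o,kM)=\Ad(k)\omega$. This gives the first claim. The differential of $b\mapsto\nabla_x\Phi(o,b)$ at $eM$ is injective with image $\fa^\perp$. Its transpose is the differential of $x\mapsto\partial_b\Phi(x,eM)$ at $o$, which is thus surjective with kernel $\fa$. By equivariance, the differential at any $(x,b)$ is surjective with kernel $T_xF(x,b)$. Finally, $F(x',b)=F(x,b)$ for $x'\in F(x,b)$, because $A$ fixes $eM$.
\end{proof}

We now localize. Fix $x_0\in Y_0$, $b_0\in K/M$ and a unit vector $\omega_0\in\cC'$. By compactness it suffices to work near these points. Everything below depends smoothly on $\omega$, which we omit from the notation. Take coordinates $b\in\R^m$ near $b_0$. Choose a defining function $f$ of $Y$ near $x_0$ whose Hessian is positive definite on $T_{x_0}Y$. After a partition of unity and opening the square, we must show that the operator $\cK$ with kernel
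\begin{equation}\label{eq:kernel}
h^{-m}\int e^{i(\Phi(x,b')-\Phi(x,b))/h}\,\overline{a(x,b)}\,a(x,b')\,\delta(f(x))\,dx
\end{equation}
has norm $O(1)$ on $L^2(\R^m)$. Here $a$ is smooth and is supported as close to $(x_0,b_0)$ as we please.

Following Kuranishi's device, write
\[
\Phi(x,b')-\Phi(x,b)=(b-b')\cdot\eta,\qquad
\eta=\eta(x,b,b')=-\int_0^1\partial_b\Phi(x,b'+\tau(b-b'))\,d\tau .
\]
This function is symmetric in $b$ and $b'$. By Lemma \ref{lemma:phase} we can choose $t(x)\in\R^r$ so that $x\mapsto(\eta,t)$ is a coordinate system near $x_0$ for all $b,b'$ near $b_0$. When $b=b'$, the level sets of $\eta$ are pieces of the flats $F(x,b)$. Put $z=(b,b',\eta)$, let $z_0$ be its value at the base point, and write $f=\widetilde f(z,t)$. Then \eqref{eq:kernel} equals
\begin{equation}\label{eq:kernel2}
h^{-m}\int e^{i(b-b')\cdot\eta/h}\kappa(z)\,d\eta,\qquad \kappa(z)=\int\widetilde a(z,t)\,\delta(\widetilde f(z,t))\,dt,
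\end{equation}
with $\widetilde a$ smooth. Interchanging $b$ and $b'$ conjugates $\kappa$; we call such a function \emph{Hermitian}.

If $F(x_0,b_0)$ is transversal to $Y$, then $\partial_t\widetilde f\neq0$ and $\kappa\in C_c^\infty$. The kernel is then $O(h^{-m}(1+|b-b'|/h)^{-m-1})$, and $\cK$ is bounded by Schur's test.

From now on suppose that $F(x_0,b_0)$ is tangent to $Y$. Flats are totally geodesic, so $t\mapsto\widetilde f(z_0,t)$ has a nondegenerate minimum. By the Morse lemma with parameters we may change $t$ so that
\[
\widetilde f(z,t)=\ell(z)+|t|^2 .
\]
The minimum value $\ell(z)$ is symmetric in $b$ and $b'$, and $\partial_\eta\ell\neq0$ because $df\neq0$. Let $x(z)\in S$ be the point where the minimum is attained. The mean of a smooth function over the sphere $|t|=\varrho$ is smooth and even in $\varrho$, so it is a smooth function of $\varrho^2$ by Whitney's theorem. Polar coordinates therefore give
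\begin{equation}\label{eq:kappa}
\kappa(z)=(-\ell(z))_+^{r/2-1}c(z).
\end{equation}
Here $c$ is smooth, Hermitian, and supported as close to $z_0$ as we please. For $r=2$ the first factor is the characteristic function of $\{\ell<0\}$.

Extend $\ell$ from a neighborhood of $z_0$ to a real symmetric function in $C_c^\infty(\R^{3m})$. Let $V_s[c]$ be the operator with kernel
\[
h^{-m}\int e^{i\varphi_s(z)/h}c(z)\,d\eta,\qquad \varphi_s(z)=(b-b')\cdot\eta+s\ell(z).
\]
The derivatives of $\varphi_s$ of order at least two are bounded, and the determinant of $\partial_{(b,\eta)}\partial_{(b',\eta)}\varphi_s$ is $\pm1+O(s)$. The $L^2$ boundedness theorem for such phases \cite{AF} gives a $\delta>0$ with
\begin{equation}\label{eq:Vbound}
\|V_s[c]\|\ll1\qquad(|s|\leq\delta),
\end{equation}
uniformly for $c$ in bounded subsets of $C_c^\infty$. The next two lemmas are needed only for $r=2$. Let $L$ be the semiclassical Weyl quantization of $\ell_0(b,\eta)=\ell(b,b,\eta)$. It is bounded and self-adjoint.

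\begin{lemma}\label{lemma:compose}
After decreasing $\delta$, there are a neighborhood $Z$ of $z_0$ and a smooth positive function $\gamma(s,z)$ on $[-\delta,\delta]\times Z$ such that
\[
V_s[c]\,L=V_s[(\ell-s^2\gamma)c]+O(h)
\]
in operator norm, uniformly for $|s|\leq\delta$ and for $c$ in bounded subsets of $C_c^\infty(Z)$.
\end{lemma}

\begin{proof}
Apply the transpose of $L$ to $e^{i\varphi_s/h}c$ in the variable $b'$. The usual expansion and \eqref{eq:Vbound} give $V_s[c]L=V_s[(\ell-\Delta)c]+O(h)$, where
\[
\Delta(s,z)=\ell(z)-\ell_0(b',-\partial_{b'}\varphi_s(z)).
\]
Near $(0,z_0)$, the set $C=\{(s,z):\partial_\eta\varphi_s=0\}$ is a manifold with coordinates $(s,b',\eta)$. We compute $\Delta$ on $C$. If $s=0$ then $b=b'$ and $\Delta=0$.

Let $s\neq0$ and $x=x(z)$. In the coordinates $(\eta,t)$ we see that $x$ is a critical point of
\[
x\longmapsto\Phi(x,b')-\Phi(x,b)+sf(x)=\varphi_s(z)+s|t|^2 .
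\]
It follows that $\partial_{b'}\varphi_s=(\partial_b\Phi)(x,b')=-\eta(x,b',b')$. Hence
\[
\Delta=f(x)-\min_{F(x,b')}f,
\]
the minimum being taken near $x_0$. Put $\xi=\nabla_x\Phi(x,b')$. The critical point equation is $\nabla_x\Phi(x,b)=\xi+s\nabla f(x)$, and both $\xi$ and $\nabla_x\Phi(x,b)$ are unit vectors. Therefore
\[
\langle\xi,\nabla f(x)\rangle=-\tfrac s2|\nabla f(x)|^2 .
\]
The geodesic through $x$ in the direction $\xi$ stays in $F(x,b')$. Following it for time $\varepsilon s$, with $\varepsilon>0$ small and fixed, decreases $f$ by $\gg s^2$. So $\Delta\gg s^2$ on $C$. Since $\Delta|_C$ is smooth and vanishes at $s=0$, it equals $s^2\gamma(s,b',\eta)$ with $\gamma$ smooth and positive.

Consequently $\Delta=s^2\gamma+e\cdot\partial_\eta\varphi_s$ near $(0,z_0)$, with $e$ smooth. Integration by parts in $\eta$ shows that the last term contributes $O(h)$.
\end{proof}

\begin{lemma}\label{lemma:Hilbert}
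Let $c\in C_c^\infty(Z)$ be Hermitian, and let $\theta$ be a smooth real odd function supported in $\frac12\leq|s|\leq2$. Put $H_\sigma=\sigma^{-1}\int\theta(s/\sigma)V_s[c]\,ds$. Then $\|\sum_\sigma H_\sigma\|\ll1$, where $\sigma$ runs over the powers of two in $[h,\delta/2]$.
\end{lemma}

\begin{proof}
Consider amplitudes $a(s,z)$ supported in $|s|\leq2\sigma$ such that $a$ and $\sigma\partial_sa$ are bounded in $C_c^\infty(Z)$, uniformly in $s$. Put $H[a]=\sigma^{-1}\int V_s[a(s,\cdot)]\,ds$, so that $\|H[a]\|\ll1$. We have $\ell e^{i\varphi_s/h}=-ih\partial_se^{i\varphi_s/h}$. So Lemma \ref{lemma:compose} and integration by parts in $s$ give
\begin{equation}\label{eq:HL}
H[a]L=\frac{ih}{\sigma}H[\sigma\partial_sa]-\sigma^2H[(s/\sigma)^2\gamma a]+O(h).
\end{equation}
Let $\tau_\sigma=\max(h/\sigma,\sigma^2)$ and $\varepsilon_\sigma=\sigma+\min(\sigma^3/h,h/\sigma^3)$. We claim that
\begin{equation}\label{eq:twobounds}
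\|H_\sigma L\|\ll\tau_\sigma,\qquad H_\sigma=\tau_\sigma^{-1}H[a]L+O(\varepsilon_\sigma)
\end{equation}
for a suitable amplitude $a$. The first assertion is immediate from \eqref{eq:HL}. For the second, take $a=-(\sigma/s)^2\gamma^{-1}\theta(s/\sigma)c$ in \eqref{eq:HL} if $\sigma^3\geq h$. If $\sigma^3<h$, take $a=-i\Theta(s/\sigma)c$, where $\Theta$ is the primitive of $\theta$ supported in $[-2,2]$. This primitive exists because $\theta$ is odd.

Use the spectral theorem to define $\Lambda_\sigma=\min(|L|/\tau_\sigma,\tau_\sigma/|L|)+\varepsilon_\sigma$. Apply the first part of \eqref{eq:twobounds} on the spectral subspace $|L|>\tau_\sigma$ and the second on its complement. This gives $\|H_\sigma u\|\ll\|\Lambda_\sigma u\|$ for all $u$, that is, $H_\sigma^*H_\sigma\leq C^2\Lambda_\sigma^2$ for a constant $C$. Since $V_s[c]^*=V_{-s}[c]$, the operator $iH_\sigma$ is self-adjoint. The square root is operator monotone, so
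\[
\pm iH_\sigma\leq|iH_\sigma|\leq C\Lambda_\sigma .
\]
We have $\sum_\sigma\varepsilon_\sigma\ll1$, and the numbers $\tau_\sigma$ form at most two geometric progressions. Hence $\sum_\sigma\Lambda_\sigma$ is a uniformly bounded function of $L$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Poisson}]
Only the tangent case remains. We may take $\delta$ to be a power of two. Now shrink the support of $c$ so that it lies in $Z$ and so that $|b-b'|\leq\frac\delta4|\partial_\eta\ell|$ on it. For $|s|\geq\delta/2$ we then have $|\partial_\eta\varphi_s|\gg|s|$, and integration by parts gives
\begin{equation}\label{eq:larges}
\|V_s[c]\|\ll_J h^{-m}(h/|s|)^J\qquad\text{for every }J.
\end{equation}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near the range of $\ell$, and put
\[
w(R)=\frac1{2\pi}\int_{-\infty}^0\chi(v)(-v)^{r/2-1}e^{-iRv}\,dv\ll(1+|R|)^{-r/2}.
\]
By \eqref{eq:kernel2}, \eqref{eq:kappa} and Parseval's formula, which applies because $\partial_\eta\ell\neq0$, we have
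\[
\cK=\int_{-\infty}^\infty w(R)V_{hR}[c]\,dR .
\]
If $r\geq3$ then $w$ is integrable, and \eqref{eq:Vbound} and \eqref{eq:larges} finish the proof.

If $r=2$ then $w(R)=i/(2\pi R)+O(R^{-2})$. Choose $\theta$ as in Lemma \ref{lemma:Hilbert} so that the sum of $\sigma^{-1}\theta(s/\sigma)$ over all powers of two is $1/s$. The partial sum over $h\leq\sigma\leq\delta/2$ equals $1/s$ for $2h\leq|s|\leq\delta/2$. It is $O(\min(1/h,1/|s|))$ everywhere and vanishes for $|s|\geq\delta$. Thus $\cK=\frac i{2\pi}\sum_\sigma H_\sigma+O(1)$ by \eqref{eq:Vbound} and \eqref{eq:larges}, and Lemma \ref{lemma:Hilbert} applies.
\end{proof}

\section{The upper bound}\label{section:upper}
We now pass from Poisson integrals to approximate joint eigenfunctions. We return to the notation \eqref{eq:P}, and write $P^\alpha=P_1^{\alpha_1}\cdots P_r^{\alpha_r}$.

\begin{proposition}\label{prop:quasimode}
Let $Y_0$ be a compact subset of a curved hypersurface. For $\nu\in\cC$ with $|\nu|\geq1$ and all $v\in C_c^\infty(S)$, we have
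\[
\|v\|_{L^2(Y_0)}^2\ll\sum_{|\alpha|\leq d}h^{-2|\alpha|}\|P^\alpha v\|_{L^2(S)}^2 .
\]
\end{proposition}

\begin{proof}
The map $(p_1,\dots,p_r)$ is injective on $\overline{\fa}_+$ and is a local diffeomorphism at regular points. Together with the growth of $p_1$, this gives
\[
h|\lambda-\nu|\ll\sum_i|p_i(h\lambda)-p_i(h\nu)|\qquad(\lambda\in\fa_+).
\]
By \eqref{eq:Plancherel} we obtain
\begin{equation}\label{eq:weighted}
\int_{\fa_+}(1+|\lambda-\nu|)^{2d}\|\widehat v_\lambda\|_2^2\,\varpi(\lambda)\,d\lambda\ll\sum_{|\alpha|\leq d}h^{-2|\alpha|}\|P^\alpha v\|_2^2 .
\end{equation}
Next we claim that for all $\lambda\in\fa_+$,
\begin{equation}\label{eq:alllambda}
\varpi(\lambda)^{1/2}\|\cP_\lambda u\|_{L^2(Y_0)}\ll(1+|\lambda-\nu|)^{m/2}\|u\|_2 .
\end{equation}
Choose a cone $\cC'$ as in Proposition \ref{prop:Poisson} with $\cC\setminus\{0\}$ in its interior. For $\lambda\in\cC'$ with $|\lambda|\geq1$, that proposition gives \eqref{eq:alllambda}. For other $\lambda$ we have $1+|\lambda|\ll1+|\lambda-\nu|$, and the trivial bound $\|\cP_\lambda u\|_{L^2(Y_0)}\ll\|u\|_2$ suffices. Now insert \eqref{eq:alllambda} into the inversion formula, and use Cauchy's inequality and \eqref{eq:weighted}. The remaining integral $\int(1+|\lambda-\nu|)^{m-2d}d\lambda$ is bounded because $2d-m>r$.
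\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For $|\nu|\leq1$ the result is elliptic regularity. Otherwise apply Proposition \ref{prop:quasimode} to $v=\chi\phi$, where $\chi\in C_c^\infty(S)$ equals $1$ on the support of $\psi$. Since $P_i\phi=0$, for any operator $Q$ we have
\begin{equation}\label{eq:commutator}
h^{-|\alpha|}P^\alpha Q\phi=\big((h^{-1}\mathrm{ad}\,P)^\alpha Q\big)\phi .
\end{equation}
For $Q=\chi$, the operator on the right is a semiclassical differential operator with compactly supported coefficients. So \eqref{eq:commutator} is bounded in $L^2(S)$, by the elliptic estimate for $P_1$.
\end{proof}

For $Q=\Op(q)$, the operator on the right of \eqref{eq:commutator} has principal symbol $(-iX)^\alpha q$. This gives a refinement that we shall use in Section \ref{section:asymptotics}.

\begin{corollary}\label{cor:microlocal}
Along a sequence with semiclassical measure $\mu$, we have
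\[
\limsup\|\Op(q)\phi\|_{L^2(Y_0)}^2\ll\sum_{|\alpha|\leq d}\int|X^\alpha q|^2\,d\mu,
\]
with an implied constant independent of $q\in C_c^\infty(T^*S)$.
\end{corollary}

\section{A projection}\label{section:projection}
This section uses only the structure of $\mathfrak g$, and it is where we need $G$ to be simple. Let $\omega\in\fa_+$ and $\cO=\Ad(K)\omega$, and let $E\subset\fp$ be a subspace. We call $\xi\in\cO$ \emph{simple} if
\[
(\xi+E)\cap\cO=\{\xi\}\qquad\text{and}\qquad E\cap T_\xi\cO=0 .
\]

\begin{proposition}\label{prop:simple}
If $\dim E<r$, the simple points form a nonempty open subset of $\cO$. If $\dim E=1$, this subset has full measure.
\end{proposition}

The proof depends on the next lemma. It may be compared with the theorem of Berndt and Olmos \cite{BO} that a proper totally geodesic submanifold of $S$ has codimension at least $r$. Let $\pr:\fp\to\fa$ be the orthogonal projection.

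\begin{lemma}\label{lemma:position}
If $\dim E<r$, there is $k\in K$ such that $\pr$ is injective on $\Ad(k)E$, and $\Ad(k)E$ is orthogonal to a regular element $H\in\fa$.
\end{lemma}

\begin{proof}
Let $I_k=\pr(\Ad(k)E)$, and let $j<r$ be the largest value of $\dim I_k$. For a root $\alpha\in\fa$, the set
\[
K_\alpha=\{k\in K:\dim(I_k+\R\alpha)\leq j\}
\]
is real analytic. Suppose that $K_\alpha=K$. Then $\alpha\in I_k$ whenever $\dim I_k=j$. We have $I_{wk}=wI_k$ for $w$ in the normalizer of $\fa$, so such an $I_k$ contains $W\alpha$. But $W\alpha$ spans $\fa$ since the root system is irreducible, and this contradicts $j<r$. As $K$ is connected, every $K_\alpha$ has measure zero.

Choose $k$ outside all the $K_\alpha$. Then $I_k$ has dimension $j$ and contains no root. Its orthogonal complement in $\fa$ lies in no wall, so it contains a regular element $H$. This $H$ is orthogonal to $E'=\Ad(k)E$.

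Suppose that $v\in E'$ and $\pr v=0$. Choose $v_1,\dots,v_j\in E'$ whose projections form a basis of $I_k$. For $V\in\fk$ and $t\neq0$, the $j+1$ vectors $\pr(\Ad(e^{tV})v_i)$ and $t^{-1}\pr(\Ad(e^{tV})v)$ are dependent, by the maximality of $j$. Letting $t\to0$ gives $\pr[V,v]\in I_k$. Hence
\[
\langle V,[v,H]\rangle=\langle[V,v],H\rangle=0\qquad\text{for all }V\in\fk .
\]
So $[v,H]=0$. Since $H$ is regular we get $v\in\fa$, and therefore $v=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:simple}]
We may assume that $k=1$ in Lemma \ref{lemma:position}. A critical point of $\langle\cdot,H\rangle$ on $\cO$ commutes with $H$, so it lies in $\cO\cap\fa=W\omega$. The maximum is thus attained only at the point $\xi\in W\omega$ in the same chamber as $H$. Since $\langle\cdot,H\rangle$ is constant on $\xi+E$, this set meets $\cO$ only in $\xi$. Also $T_\xi\cO=\fa^\perp$ meets $E$ trivially. So $\xi$ is simple. Near a simple point the map $\cO\to\fp/E$ is an injective immersion, and compactness of $\cO$ then shows that the simple points form an open set.

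Now let $\dim E=1$, and let $s_E$ be the reflection in $E^\perp$. Since $\cO$ lies on a sphere about $0$, every point that is not simple belongs to the real analytic set $\{\xi\in\cO:s_E\xi\in\cO\}$. If this set had positive measure, it would be all of $\cO$. Every simple point would then satisfy $s_E\xi=\xi$. So an open subset of $\cO$, and hence all of $\cO$, would lie in $E^\perp$. This is impossible because $K$ acts irreducibly on $\fp$.
\end{proof}

\section{The lower bound}\label{section:lower}
Fix a sequence with semiclassical measure $\mu$, and let $Y$ have codimension $k$ with $1\leq k<r$. Let $\Sigma_Y$ be the part of $\Sigma$ lying over $Y$. Give it the measure $\mu_Y$ equal to $dy$ times the invariant probability measure on the fibers. Restriction of covectors defines a proper map $\pi:\Sigma_Y\to T^*Y$.

We call $w=(x,\xi)\in\Sigma_Y$ \emph{transversal} if $F(w)$ is transversal to $Y$ at $x$. Equivalently, the conormal space $E$ of $Y$ at $x$ meets $T_\xi\Sigma_x$ trivially, that is, $\pi$ is an immersion at $w$. We call $w$ \emph{simple} if in addition it is the only point in its fiber under $\pi$. This agrees with the definition in Section \ref{section:projection}. The set $\Sigma_Y^*$ of simple points is open, and it is the preimage of the open set
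\[
\Omega=T^*Y\setminus\pi(\Sigma_Y\setminus\Sigma_Y^*).
\]

\begin{proposition}\label{prop:lower}
If $\mu\geq c_0\mu_0$, then
\[
\liminf\cN(\phi)\geq c_0\int_{\Sigma_Y^*}\psi\,d\mu_Y .
\]
\end{proposition}

We first work near a transversal point. There the equations $P_i\phi=0$ can be solved for the normal derivatives, as is done for a single operator in \cite{KTZ}.

\begin{lemma}\label{lemma:transversal}
Every transversal point has a neighborhood $U$ in $T^*S$ with the following property. Let $Q\in\Psi(S)$ have principal symbol $q$ and wavefront set in $U$, and let $B\in\Psi(Y)$ have principal symbol $b\geq0$. If $\mu\geq c_0\mu_0$, then
\[
\liminf\operatorname{Re}\big\langle B(Q\phi)|_Y,(Q\phi)|_Y\big\rangle\geq c_0\int(b\circ\pi)|q|^2\,d\mu_Y .
\]
If $\mu=\mu_0$, the inner product converges to $\int(b\circ\pi)|q|^2\,d\mu_Y$.
\end{lemma}

\begin{proof}
Choose coordinates $(y,z)\in\R^{d-k}\times\R^k$ in which $Y=\{z=0\}$ and the Riemannian measures of $S$ and $Y$ are $dy\,dz$ and $dy$. Let $(\eta,\zeta)$ be the dual variables. We work in this chart and ignore errors that are $O(h^\infty)$ with all derivatives.

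Transversality says that the matrix $(\partial p_i/\partial\zeta_j)$ has rank $k$. Solve $k$ of the equations $p_i=p_i(h\nu)$ for $\zeta$ by the implicit function theorem. On a fixed neighborhood $U$ this gives
\[
\zeta_j-e_j(y,z,\eta)=\sum_ic_{ji}\,\big(p_i-p_i(h\nu)\big)\qquad(1\leq j\leq k),
\]
where $e_j$ is real, and $e_j$ and $c_{ji}$ are smooth uniformly in $h$. Extend $e_j$ to have compact support, and let $E_j(z)$ be its Weyl quantization in $y$, which is self-adjoint. Since $P_i\phi=0$, the symbol calculus gives
\begin{equation}\label{eq:evolution}
(-ih\partial_{z_j}-E_j)Q\phi=hQ_j\phi,
\end{equation}
where $Q_j\in\Psi(S)$ again has wavefront set in $U$.

Consider all functions of the form
\[
J(z)=\big\langle B(z)(Q\phi)(\cdot,z),(Q'\phi)(\cdot,z)\big\rangle_{L^2(dy)},
\]
where $Q$ and $Q'$ have wavefront set in $U$, and $B(z)$ has a symbol in $(y,z,\eta)$ that is bounded with all derivatives. Each such $J$ is bounded in $L^1(dz)$. By \eqref{eq:evolution},
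\[
\partial_{z_j}J=\big\langle(\partial_{z_j}B+\tfrac ih[B,E_j])Q\phi,Q'\phi\big\rangle+i\langle BQ_j\phi,Q'\phi\rangle-i\langle BQ\phi,Q_j'\phi\rangle,
\]
which is a sum of three functions of the same form. Hence every derivative of $J$ is bounded in $L^1$. By Sobolev's inequality, $J$ is bounded in $C^1$.

Now take $Q'=Q$ and $B(z)=B$. For a test function $\theta$ we have
\[
\int\theta(z)J(z)\,dz\longrightarrow\int\theta\, b\,|q|^2\,d\mu .
\]
With $\mu_0$ in place of $\mu$, the right side is $\int\theta(z)J_0(z)\,dz$, where $J_0$ is continuous and $J_0(0)=\int(b\circ\pi)|q|^2d\mu_Y$. So every locally uniform limit of $J$ is real and at least $c_0J_0$, and it equals $J_0$ if $\mu=\mu_0$. The lemma follows from the Arzel\`a--Ascoli theorem on setting $z=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Recall that if a tempered family on $S$ has compact wavefront set, then the wavefront set of its restriction to $Y$ lies in the set obtained by restricting those covectors to $TY$. Suppose that $B\in\Psi(Y)$ has wavefront set in a small neighborhood of a point of $\Omega$. The preimage of this set under $\pi$ is empty or lies near a single transversal point. Choose $Q$ as in Lemma \ref{lemma:transversal} that is microlocally the identity near the preimage, taking $Q=0$ if it is empty. Then
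\[
\langle B\phi|_Y,\phi|_Y\rangle=\langle B(Q\phi)|_Y,(Q\phi)|_Y\rangle+O(h^\infty).
\]
By a partition of unity, for any $B$ with wavefront set in $\Omega$ and principal symbol $b\geq0$ we get
\begin{equation}\label{eq:onOmega}
\liminf\operatorname{Re}\langle B\phi|_Y,\phi|_Y\rangle\geq c_0\int b\circ\pi\,d\mu_Y .
\end{equation}
If $\mu=\mu_0$, the inner product converges to $\int b\circ\pi\,d\mu_Y$.

Take $B=\chi\Op(b_1)^*\Op(b_1)\chi$, where $b_1\in C_c^\infty(\Omega)$ satisfies $0\leq b_1\leq1$, and $\chi\in C_c^\infty(Y)$ is real with $\chi^2\leq\psi$. Since $\|\Op(b_1)\|\leq1+o(1)$, the left side of \eqref{eq:onOmega} is at most $\liminf\cN(\phi)$. Finally let $b_1$ increase to $1$ on $\Omega$, and let $\chi^2$ increase to $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose a sequence that realizes $\liminf\cN(\phi)$ and has a semiclassical measure. Theorem \ref{thm:AS} allows us to apply Proposition \ref{prop:lower}. By Proposition \ref{prop:simple}, the set $\Sigma_Y^*$ has positive measure in every fiber, and full measure if $Y$ is a hypersurface. Both assertions follow.
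\end{proof}

\section{Asymptotics}\label{section:asymptotics}
To obtain an asymptotic, we must show that the restrictions carry no mass outside $\Omega$. This is where the upper bound is used. Theorem \ref{thm:asymptotic} follows from Theorem \ref{thm:SV} and the next result, which holds for all $G$ and $\Gamma$.

\begin{theorem}\label{thm:transfer}
Let $Y$ be a curved hypersurface. If a sequence of Maass forms has semiclassical measure $\mu_0$, then the restrictions $\phi|_Y$ have semiclassical measure $\pi_*\mu_Y$, and $\cN(\phi)\to\int_Y\psi\,dy$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:upper} the restrictions are locally bounded in $L^2(Y)$. Let $\widetilde\mu$ be the semiclassical measure of any subsequence of them. We saw after \eqref{eq:onOmega} that $\widetilde\mu=\pi_*\mu_Y$ on $\Omega$. By Proposition \ref{prop:simple}, the complement of $\Omega$ is null for $\pi_*\mu_Y$. It therefore suffices to prove that $\widetilde\mu(Z)=0$ for each compact set $Z\subset T^*Y\setminus\Omega$.

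Fix a compact set $Y_0\subset Y$ whose interior contains the projection of $Z$, and a function $\chi\in C_c^\infty(S)$ equal to $1$ near $Y_0$. Let $\mathcal G$ be the compact set of points of $\Sigma_Y$ over $Y_0$ that are not transversal. These are critical points of the natural map $\Sigma_Y\to G/MA$. By Sard's theorem, the image of $\mathcal G$ is a compact null set. Choose a smooth function $0\leq\theta\leq1$ on $G/MA$ that equals $1$ near this image and is supported in a small neighborhood of it. Extend $\chi\theta$ from $\Sigma$ to a function $q_0\in C_c^\infty(T^*S)$ equal to $1$ near $\mathcal G$. The fields $X_i$ are tangent to $\Sigma$ and annihilate $\theta$, so $X^\alpha q_0=\theta X^\alpha\chi$ on $\Sigma$. Given $\varepsilon>0$, Corollary \ref{cor:microlocal} thus allows us to choose $\theta$ so that
\[
\limsup\|\Op(q_0)\phi\|_{L^2(Y_0)}\leq\varepsilon .
\]

Every point of $\Sigma$ over $Y_0$ in the support of $1-q_0$ is transversal. We can therefore find $q_1,\dots,q_l$, each supported in a neighborhood given by Lemma \ref{lemma:transversal}, such that $q_0+\dots+q_l=1$ near the part of $\Sigma$ over $Y_0$. Then $\phi=\sum_j\Op(q_j)\phi+O(h^\infty)$ on $Y_0$. Let $b\in C_c^\infty(T^*Y)$ be supported over the interior of $Y_0$, with $0\leq b\leq1$ and $b=1$ on $Z$. The triangle inequality and Lemma \ref{lemma:transversal} give
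\[
\widetilde\mu(Z)^{1/2}\leq\lim\|\Op(b)(\phi|_Y)\|_{L^2(Y)}\leq\varepsilon+\sum_{j=1}^l\Big(\int(b\circ\pi)^2|q_j|^2\,d\mu_Y\Big)^{1/2}.
\]
As $b$ decreases to the characteristic function of $Z$, the sum tends to zero, because $\mu_Y(\pi^{-1}Z)=0$. Since $\varepsilon$ is arbitrary, $\widetilde\mu(Z)=0$. Hence $\widetilde\mu=\pi_*\mu_Y$.

The wavefront set of $\phi|_Y$ lies in the unit coball bundle of $Y$, so no mass is lost at infinity in the fibers. It follows that $\cN(\phi)\to\int\psi\,d\mu_Y=\int_Y\psi\,dy$.
\end{proof}

\end{document}
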